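\documentclass[12pt]{amsproc}
\usepackage{amssymb}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{corollary}[theorem]{\sc Corollary}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Fix}{Fix}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathcal E}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fr}{\mathfrak r}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Engel-like conditions]{Right-orderable groups with Engel-like conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an element $x$ of a group $G$, denote by $E_n(x)$ the subgroup generated by the commutators $[y,x,\dots,x]$ with $y\in G$ and $n$ copies of $x$. Suppose that every $E_n(x)$ is polycyclic of Hirsch length at most $h$. Shumyatsky showed that if $G$ is orderable, then a term of its lower central series is polycyclic, and that the index of this term and its Hirsch length are bounded in terms of $h$ and $n$. We prove that for each $\eps>0$ there is a number $c$, depending only on $n$ and $\eps$, such that $\gamma_c(G)$ is polycyclic of Hirsch length at most $h^{1+\eps}$. This fails for $\eps=0$. For right-orderable groups we obtain the same conclusion with the bound $\max\{2h-1,h^{1+\eps}\}$. In particular, right-orderable $n$-Engel groups are nilpotent. The proof includes the result that every right-orderable group satisfying a nontrivial law is locally indicable.
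\end{abstract}
\maketitle

\section{Introduction}

A group is $n$-Engel if it satisfies the law $[y,{}_n\,x]=1$, where $[y,{}_n\,x]$ is the left-normed commutator $[y,x,\dots,x]$ with $n$ copies of $x$. The distance of a group $G$ from this law can be measured by the subgroups
$$E_n(x)=\langle\,[y,{}_n\,x]\mid y\in G\,\rangle .$$
Bounds on these subgroups often force $G$ to be close to nilpotent; see \cite{KS} for finite groups. A group is right-orderable if it carries a total order preserved by multiplication on the right, and orderable if it carries one preserved on both sides. By a theorem of Kim and Rhemtulla \cite{KR}, orderable $n$-Engel groups are nilpotent. Shumyatsky \cite{Sh} extended this as follows. Write $h(K)$ for the Hirsch length of a polycyclic group $K$, and say that $G$ \emph{satisfies $\E(n,h)$} if $E_n(x)$ is polycyclic with $h(E_n(x))\leq h$ for all $x\in G$. He proved that an orderable group $G$ satisfying $\E(n,h)$ has a finitely generated nilpotent normal subgroup $N$ such that $h(N)\leq h^*$ and $G/N$ is nilpotent of class at most $c^*$. Here both $h^*$ and $c^*$ depend on $h$ and $n$.

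We separate the two parameters, find the right order of $h^*$, and weaken orderability to right-orderability. As usual, $\gamma_j(G)$ is the $j$th term of the lower central series.

\begin{theorem}\label{main}
For every $n\geq1$ and $\eps>0$ there is $c=c(n,\eps)$ with the following property. If $h\geq0$ and $G$ is a right-orderable group satisfying $\E(n,h)$, then $\gamma_c(G)$ is polycyclic and
$$h(\gamma_c(G))\leq\max\{2h-1,\ h^{1+\eps}\}.$$
If $G$ is orderable, then $\gamma_c(G)$ is nilpotent and $h(\gamma_c(G))\leq h^{1+\eps}$.
\end{theorem}

For example, in Shumyatsky's theorem one can take $h^*=h^2$ and $c^*$ depending only on $n$. If the class is allowed to grow linearly with $h$, the $\eps$ disappears.

\begin{theorem}\label{second}
For every $n\geq1$ there is $d=d(n)$ with the following property. If $h\geq1$ and $G$ is a right-orderable group satisfying $\E(n,h)$, then $\gamma_{dh}(G)$ is polycyclic of Hirsch length at most $2h-1$. If $G$ is orderable, then $\gamma_{dh}(G)$ is nilpotent of Hirsch length at most $h$.
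\end{theorem}

The examples in Section 6 show that no bound linear in $h$ is possible in Theorem \ref{main}. They also show that, whatever class is allowed, the bound $h$ in Theorem \ref{second} is best possible for all $h\geq2$, and the bound $2h-1$ is best possible when $n\geq2$ and $h$ is a power of $2$. We make no claim that the index $dh$ is optimal.

The case $h=0$ of Theorem \ref{main} answers Problem 2.25 of \cite{BGKM}, and with it Rhemtulla's Problem 2.8 in the same list. The answer was known for $n\leq4$ (see \cite{LM} and the comments in \cite{BGKM}).

\begin{corollary}
Every right-orderable $n$-Engel group is nilpotent, of class bounded in terms of $n$.
\end{corollary}

One ingredient of the proof is of independent interest. A group is locally indicable if each of its nontrivial finitely generated subgroups maps onto $\Z$. In Section 3 we prove the following.
\medskip

{\em Every right-orderable group that satisfies a nontrivial law is locally indicable.}
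\medskip

This question is recorded as open by Navas \cite{Na}; see also the comment on Problem 2.35 in \cite{BGKM}. The corresponding statement for amenable groups is due to Morris \cite{Mo}. Our argument does not settle Linnell's more general question \cite[Problem 2.35]{BGKM}, in which the group is only assumed to have no nonabelian free subgroups.

\section{Preliminaries}

The condition $\E(n,h)$ passes to subgroups and quotients. Groups and linear operators act on the right. In a Lie algebra $L$ we put $y\ad a=[y,a]$, and we denote by $\fe_j(a)$ the subalgebra generated by $L(\ad a)^j$.

We rely on Zelmanov's theorem \cite{Ze}: for each $s$ there is a number $z(s)$ such that a Lie algebra of characteristic zero in which $(\ad a)^s=0$ for all $a$ is nilpotent of class at most $z(s)$. The first lemma is a known consequence of it.

\begin{lemma}\label{assoc}
There are positive integers $m$ and $q$, depending only on $n$, such that in the free associative $\Q$-algebra on $X_1,\dots,X_m$ we have
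$$X_1\cdots X_m=\sum_{i=1}^q u_i\,\ell_i^{\,n}\,v_i$$
for some polynomials $u_i,v_i$ and some Lie polynomials $\ell_i$.
\end{lemma}

\begin{proof}
Let $B$ be the quotient of $\Q\langle X_1,X_2,\dots\rangle$ by the ideal generated by the $n$th powers of all Lie polynomials. Let $\mathfrak l\subseteq B$ be the image of the set of Lie polynomials. Form the Lie algebra $B\rtimes\mathfrak l$, in which $B$ is an abelian ideal and $[b,\ell]=b\ell$. In $\mathfrak l$ we have $(\ad\ell)^{2n-1}=0$. So for any $a\in B\rtimes\mathfrak l$ the operator $(\ad a)^{2n-1}$ has image in $B$, while $(\ad a)^n$ annihilates $B$. With $m=z(3n)$ we get $X_1\cdots X_m=[1,X_1,\dots,X_m]=0$ in $B$. Now set $X_j=0$ for $j>m$.
\end{proof}

The letters $m$ and $q$ keep this meaning from now on. Note that $m$ may be increased without changing $q$.

The subalgebras $\fe_j(a)$ need not be ideals, but the next lemma is a substitute. It plays a role similar to that of \cite[Lemma 2.2]{Sh}, and it involves no nilpotency class.

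\begin{lemma}\label{ideal}
For every element $a$ of a Lie algebra $L$ and every $j\geq1$ we have $[\fe_{3j}(a),L]\subseteq\fe_j(a)$.
\end{lemma}

\begin{proof}
Put $\delta=\ad a$, and consider the commuting operators $\alpha=\delta\otimes1$ and $\beta=1\otimes\delta$ on $L\otimes L$. The bracket $L\otimes L\to L$ intertwines $\alpha+\beta$ with $\delta$. Expanding $\alpha^{2j}=((\alpha+\beta)-\beta)^{2j}$ and multiplying by $\alpha^j$, we find polynomials $P,Q$ in $\alpha,\beta$ with $\alpha^{3j}=P(\alpha+\beta)^j+Q\alpha^j\beta^j$. Hence
$$[L\delta^{3j},L]\subseteq L\delta^j+[L\delta^j,L\delta^j]\subseteq\fe_j(a).$$
By the Jacobi identity, the elements $v\in\fe_j(a)$ with $[v,L]\subseteq\fe_j(a)$ form a subalgebra. It contains $L\delta^{3j}$, and therefore $\fe_{3j}(a)$.
\end{proof}

We use the Loomis--Whitney inequality \cite{LW}: if $\Lambda$ is a finite subset of a product of $k$ sets and $\pi_i$ deletes the $i$th coordinate, then $|\Lambda|^{k-1}\leq\prod_i|\pi_i(\Lambda)|$.

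\begin{lemma}\label{span}
Let $k\geq2$ and let $f\colon V_1\times\dots\times V_k\to V$ be a polynomial map of finite-dimensional complex vector spaces. Suppose that whenever one of the $k$ arguments is fixed, the values of $f$ span a space of dimension at most $h$. Then all values of $f$ span a space of dimension at most $h^{k/(k-1)}$.
\end{lemma}

\begin{proof}
The dimension in question equals that of the space $F$ of polynomials $\lambda\circ f$, where $\lambda\in V^*$. Choose coordinates on each $V_i$ and a monomial order. Let $\Lambda$ be the set of leading monomials of the nonzero elements of $F$, so that $|\Lambda|=\dim F$. We regard a monomial as a $k$-tuple of monomials, one on each $V_i$. It suffices to show that $|\pi_i(\Lambda)|\leq h$ for each $i$.

Let $p_1,\dots,p_t\in F$ have leading monomials with distinct images under $\pi_i$. If $g_1,\dots,g_t$ are polynomials on $V_i$, the nonzero products $g_jp_j$ have distinct leading monomials. So $p_1,\dots,p_t$ are linearly independent over $\C[V_i]$, and their matrix of coefficients over this ring has a nonzero $t\times t$ minor. Fix the $i$th argument at a point where this minor does not vanish. The $p_j$ remain linearly independent over $\C$, whence $t\leq h$.
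\end{proof}

\begin{lemma}\label{lie}
For every $n\geq1$ and $\eps>0$ there is $c_0=c_0(n,\eps)$ with the following property. Let $L$ be a finite-dimensional nilpotent complex Lie algebra with $\dim\fe_n(a)\leq h$ for all $a\in L$. Then $\dim\gamma_{c_0}(L)\leq h^{1+\eps}$, and the class of $L$ is at most $m+qh$.
\end{lemma}

\begin{proof}
Choose $k\geq2$ with $k/(k-1)\leq1+\eps$. For $i=k,k-1,\dots,1$ put $t_i=s_{i+1}+\dots+s_k$ and $s_i=3^{t_i}n$; thus $t_k=0$ and $s_k=n$. Consider
$$f(y,a_1,\dots,a_k)=y(\ad a_1)^{s_1}\cdots(\ad a_k)^{s_k}.$$
For each $i$ this element is obtained from an element of $\fe_{s_i}(a_i)$ by $t_i$ further brackets. By Lemma \ref{ideal} it lies in $\fe_n(a_i)$. Treating $(y,a_1)$ as one argument, we see from Lemma \ref{span} that the span $J$ of the values of $f$ has dimension at most $h^{1+\eps}$. The space $J$ is invariant under the automorphisms $\exp(t\ad b)$, so it is an ideal. Taking all $a_i$ equal shows that $(\ad a)^s=0$ on $L/J$, where $s=s_1+\dots+s_k$. Thus $c_0=z(s)+1$ has the required property.

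For the second claim we adapt the class--breadth argument of \cite{LNW}. Let $L$ have class $e>m$. By Lemma \ref{assoc}, every product $P=\ad a_1\cdots\ad a_m$ has rank at most $qh$. For each $i=1,\dots,e-m$, the tuples with $\gamma_i(L)P\not\subseteq\gamma_{i+m+1}(L)$ form a nonempty Zariski open subset of $L^m$. For a tuple in all these sets, the image of $P$ meets each of the sets $\gamma_{i+m}(L)\setminus\gamma_{i+m+1}(L)$. Hence $e-m\leq qh$.
\end{proof}

We recall two facts about the Malcev correspondence (see \cite[Chapter 6]{Se}). Let $K$ be a torsion-free nilpotent group and $L$ the Lie algebra of its rational completion. First, for a subgroup $S\leq K$ the rational multiples of the elements of $\log S$ form a subalgebra, which is an ideal if $S$ is normal. Secondly, call a subset of $L$ \emph{small} if it lies in a finitely generated additive subgroup. Then a subset $Y\subseteq K$ generates a finitely generated subgroup if and only if $\log Y$ is small.

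We write $\Delta$ for the augmentation ideal of $\Q G$.

\begin{lemma}\label{module}
Let $G$ be a locally polycyclic group and $M$ a $\Z G$-module whose additive group is torsion-free. Suppose that the group $M(g-1)^n$ is finitely generated for each $g\in G$. Then the subgroup $M\rho$ of $M\otimes\Q$ is finitely generated for each $\rho\in\Delta^m$.
\end{lemma}

\begin{proof}
We may assume that $G$ is polycyclic. The elements $\rho\in\Q G$ for which $M\rho$ is finitely generated form a two-sided ideal $I$, and $(g-1)^n\in I$ for all $g$. Since $G$ is a product of finitely many cyclic subgroups, $B=\Q G/I$ is finite-dimensional. By Kolchin's theorem the image of $G$ acts unitriangularly on $B$. So the rational multiples of the elements $\log g$ form a Lie subalgebra $\mathfrak l$ of $B$, and $\ell^n=0$ for all $\ell\in\mathfrak l$. By Lemma \ref{assoc}, any product of $m$ elements of $\mathfrak l$ is zero. As $g-1$ is a polynomial in $\log g$ without constant term, $\Delta^m\subseteq I$.
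\end{proof}

\section{On right-orderable groups satisfying a law}

This section is devoted to the following result.

\begin{theorem}\label{law}
A right-orderable group satisfying a nontrivial law is locally indicable.
\end{theorem}

All actions on $\R$ below are by increasing homeomorphisms, and $\Fix(H)$ denotes the set of points fixed by every element of $H$. The first lemma is an analogue for the line of the separation theorem for permutation groups \cite{BBMN}.

\begin{lemma}\label{displace}
Let $H$ act on $\R$ and let $K$ be a compact set disjoint from $\Fix(H)$. Then $Ku\cap K=\emptyset$ for some $u\in H$.
\end{lemma}

\begin{proof}
The components of $\R\setminus\Fix(H)$ are $H$-invariant open intervals. Finitely many of them meet $K$, each in a compact set. We use induction on their number, the case $K=\emptyset$ being trivial.

Let $I$ be one of these components, and let $a$ and $b$ be the least and the greatest point of $K\cap I$. The supremum of the orbit $aH$ is either infinite or fixed by $H$, so it equals $\sup I$. Choose $v\in H$ with $av>b$. Put $K_1=K\setminus I$. By induction, some $g\in H$ moves the compact set $K_1\cup K_1v\cup K_1v^{-1}$ off itself. Then both $g$ and $vgv$ move $K_1$ off itself. If $bg<a$, we can take $u=g$. If $bg\geq a$, then
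$$avgv>bgv\geq av>b,$$
and we can take $u=vgv$.
\end{proof}

Next we rule out a law by playing ping-pong for finitely many moves. This idea is used in \cite{Na}. Lemma \ref{displace} allows one of the two players to be a whole subgroup.

\begin{lemma}\label{pingpong}
Let $G$ act on $\R$ and satisfy a nontrivial law. Let $H\leq G$ and $z\in G$. If $\Fix(H)$ and $\Fix(z)$ are both unbounded above, then so is their intersection.
\end{lemma}

\begin{proof}
A free group of countable rank embeds in one of rank two. So $G$ satisfies a law $w(X,Y)=1$, where $w$ is a product of $l\geq1$ nonzero powers of $X$ and $Y$ taken alternately.

Suppose that $\Fix(H)$ and $\Fix(z)$ are disjoint on $[T,\infty)$. In this half-line choose $2l+1$ adjacent compact intervals, each meeting both sets. For $0\leq i\leq l$ let $J_i$ be the union of the middle $2i+1$ of them. By Lemma \ref{displace}, some $u\in H$ has no fixed point in $\Fix(z)\cap J_l$. Thus $u$ and $z$ have no common fixed point in $J_l$, although each of them has a fixed point in each of our intervals. Since $J_0$ is connected, it contains a point $t_0$ fixed by neither.

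Let $f\in\{u,z\}$ and $e\neq0$, and let $t\in J_i$ with $i<l$ and $tf\neq t$. The component of $\R\setminus\Fix(f)$ containing $t$ has both endpoints in $J_{i+1}$. For any sequence $t^{(N)}\to t$, the points $t^{(N)}f^{eN}$ converge, as $N\to\infty$, to one of these endpoints. That endpoint is fixed by $f$, and so it is moved by the other one of $u,z$.

Apply this observation to the $l$ factors of $w(u^N,z^N)$ in turn. We find that $t_0w(u^N,z^N)$ converges to a point fixed by $u$ or by $z$. But $t_0w(u^N,z^N)=t_0$ for all $N$, contrary to the choice of $t_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{law}]
Let $G$ be a nontrivial finitely generated right-orderable group with a nontrivial law. Being countable and right-orderable, $G$ acts faithfully on $\R$ (see \cite[Chapter 1]{DNR}). Restricting to a component of $\R\setminus\Fix(G)$, we obtain an action on a line with $\Fix(G)=\emptyset$. It need not be faithful.

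Let $A$ be the set of all $g\in G$ such that $\Fix(g)$ is unbounded above. By Lemma \ref{pingpong} and induction, any finitely many elements of $A$ have arbitrarily large common fixed points. Therefore $A$ is a subgroup, clearly normal. As $G$ is finitely generated, $A\neq G$.

Let $P$ be the set of all $g\in G$ with $tg>t$ for all large $t$. Then $G$ is the disjoint union of $P$, $A$ and $P^{-1}$, and $P$ is closed under products and conjugation. If $a\in A$ and $g\in P$, then $ag\notin A$, and $tag>t$ for large $t\in\Fix(a)$. So $AP=P$. It follows that $P$ defines a two-sided order on $G/A$.

A nontrivial finitely generated ordered group has a largest proper convex subgroup. This subgroup is normal, and by H\"older's theorem the quotient embeds in $(\R,+)$ (see \cite[Chapter 1]{BMR}). Hence $G$ maps onto $\Z$.
\end{proof}

\section{On polycyclic groups with small subgroups $E_n(x)$}

A group is poly-$\Z$ if it has a finite subnormal series with infinite cyclic factors. We reduce the Hirsch length estimates for such groups to Lemma \ref{lie}. Two standard facts on complex linear algebraic groups are needed (see \cite[Chapter IV]{Ra} and \cite[Appendix A]{Ba}). Bars denote Zariski closures.
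\begin{enumerate}
\item[(A)] If $H$ is a polycyclic subgroup of a linear algebraic group, then the unipotent radical of $\overline H$ has dimension at most $h(H)$.
\item[(B)] A poly-$\Z$ group $G$ embeds as a dense subgroup in a linear algebraic group $\mathbf G$, its algebraic hull, whose unipotent radical has dimension $h(G)$.
\end{enumerate}

\begin{proposition}\label{hull}
Let $G$ be a poly-$\Z$ group satisfying $\E(n,h)$. There are integers $r\geq0$ and $0\leq h_1\leq h$ and a finite-dimensional nilpotent complex Lie algebra $L$ such that
\begin{enumerate}
\item[(1)] $h(\gamma_j(G))\leq r+\dim\gamma_j(L)$ for all $j\geq1$;
\item[(2)] $\dim\fe_n(a)\leq h-h_1$ for all $a\in L$;
\item[(3)] $r\leq\max\{2h_1-1,0\}$;
\item[(4)] if $G$ is orderable, then $r\leq h_1$ and $G'$ is nilpotent.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\mathbf G$ as in (B) and write $\mathbf G=U\rtimes D$, where $U$ is the unipotent radical and $D$ is reductive. Since $\mathbf G$ is soluble, the identity component of $D$ is a torus, and all elements of $D$ are semisimple. The group $\mathbf G$ acts by conjugation on the Lie algebra $\fu$ of $U$. For $x\in\mathbf G$ let $\fe(x)$ be the subalgebra generated by $\fu(x-1)^n$. We claim that
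\begin{equation}\label{bound}
\dim\fe(x)\leq h\quad\text{for all }x\in\mathbf G.
\end{equation}
This is a closed condition on $x$, so we may assume that $x\in G$. By density, $\overline{E_n(x)}$ contains $[y,{}_n\,x]$ for all $y\in\mathbf G$. Thus $y\mapsto[y,{}_n\,x]$ maps $U$ into $U\cap\overline{E_n(x)}$, a group of dimension at most $h$ by (A). The differential of this map at $1$ is $(x-1)^n$, and \eqref{bound} follows.

Write $\fu=\fu_0\oplus\fv$, where $\fu_0$ is the fixed space of $D$ and $\fv=\bigoplus V_i$ is a sum of nontrivial irreducible $D$-modules. Since $[\fu_0,\fv]\subseteq\fv$, the space $\fr=\fv+[\fv,\fv]$ is a $D$-invariant ideal. Put
$$r=\dim\fr,\qquad L=\fu/\fr,\qquad h_1=\max_{x\in D}\dim\fe(x).$$
For $x\in D$ we have $\fu(x-1)^n=\fv(x-1)$, and so $\fe(x)\subseteq\fr$.

(1) Let $S=\exp(\fr+\gamma_j(\fu))$. As $D$ centralizes $U/S$, the subgroup $SD$ is normal in $\mathbf G$. The quotient $\mathbf G/SD\cong U/S$ is unipotent of class less than $j$. The image of $G$ in it is dense, so by (A) it has Hirsch length at least $\dim U-\dim S$. Since $\dim U=h(G)$, we get $h(\gamma_j(G))\leq\dim S=r+\dim\gamma_j(L)$.

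(2) Choose $x\in D$ with $\dim\fe(x)=h_1$. Lift $a\in L$ to $\tilde a\in\fu_0$ and put $g=x\exp\tilde a$. The two factors commute, so $g-1$ is invertible on $\fu(x-1)$. Hence $\fe(x)\subseteq\fe(g)\cap\fr$. On $L$ the element $g$ acts as $\exp(\ad a)$, so the image of $\fe(g)$ in $L$ is $\fe_n(a)$. Now apply \eqref{bound}.

(3) We average dimensions of fixed spaces, as in \cite{GM}, but we must also account for the part of $\fr$ fixed by $D$. Let $\pi\colon\fu\to\fu_0$ be the projection along $\fv$. Then $\fr=\fv\oplus\pi[\fv,\fv]$. By Schur's lemma, each $\pi[V_i,V_j]$ has dimension at most one. If it is nonzero, then $\pi[\cdot,\cdot]$ is a nondegenerate invariant pairing of $V_i$ with $V_j$. So $\pi[\fv,\fv]$ has a basis $z_1,\dots,z_p$ in which $z_k$ spans some $\pi[V_{i_k},V_{j_k}]$.

Suppose that $x\in D$ acts nontrivially on $V_{i_k}$. Choose an eigenvector $b\in V_{i_k}$ with eigenvalue $\lambda\neq1$, and an eigenvector $b'\in V_{j_k}$ with $\pi[b,b']\neq0$. By invariance, $b'$ has eigenvalue $\lambda^{-1}$. Both vectors lie in $\fe(x)$, so $z_k\in\pi(\fe(x))$. Also $\fv(x-1)\subseteq\fe(x)\cap\ker\pi$. Therefore, for all $x\in D$,
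\begin{equation}\label{count}
h_1\geq\sum_i\dim V_i(x-1)+|\{k: x\text{ acts nontrivially on }V_{i_k}\}|.
\end{equation}

Let $\Gamma$ be a maximal compact subgroup of $D$. It is Zariski dense, so each $V_i$ is a nontrivial irreducible $\Gamma$-module. Let $\chi_i$ be its character, and define on $\Gamma$
$$\phi_i=\frac12\Big(1-\frac{\operatorname{Re}\chi_i}{\dim V_i}\Big),\qquad \phi=\sum_i(\dim V_i)\,\phi_i+\sum_{k=1}^p\phi_{i_k}.$$
Each $\phi_i$ is continuous and has mean value $1/2$ for Haar measure. As the eigenvalues of $x\in\Gamma$ have modulus one, $\phi_i(x)\dim V_i\leq\dim V_i(x-1)$. In particular $\phi_i(x)\leq1$, and $\phi_i(x)=0$ if $x$ acts trivially on $V_i$. By \eqref{count} we have $\phi\leq h_1$ on $\Gamma$. The mean value of $\phi$ is $r/2$, so $r=0$ if $h_1=0$. If $h_1\geq1$, then continuity and $\phi(1)=0$ give $r/2<h_1$.

(4) Fix a two-sided order on $G$. A proper inclusion of convex subgroups has infinite index, so the convex subgroups form a finite chain $1=C_0<\dots<C_s=G$. Conjugation preserves the chain, so each $C_i$ is normal. Each $C_i/C_{i-1}$ embeds in $(\R,+)$ as an ordered group, and $G$ acts on it by multiplication through a homomorphism $\lambda_i\colon G\to\R_{>0}$ (see \cite[Chapter 1]{BMR}). In particular $G'$ centralizes all the factors and is nilpotent.

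The kernel of a nontrivial $\lambda_i$ has infinite index, and a group is not a finite union of subgroups of infinite index. So there is $g\in G$ with $\lambda_i(g)\neq1$ for every nontrivial $\lambda_i$. For each $i$, either $G$ acts trivially on $(C_i/C_{i-1})\otimes\C$ or $g-1$ is invertible on it.

Let $\fu_i$ be the Lie algebra of $U\cap\overline{C_i}$ for $1\leq i\leq s$, and consider the series $0\subseteq\fu_1\subseteq\dots\subseteq\fu_s=\fu$. Its $i$th factor embeds in the unipotent part of the abelian algebraic group $\overline{C_i}/\overline{C_{i-1}}$. That unipotent part is a vector space spanned by the projection of $C_i/C_{i-1}$. Thus the $i$th factor is a section of the $G$-module $(C_i/C_{i-1})\otimes\C$. Consequently, on each factor either $\mathbf G$ acts trivially or $g-1$ is invertible.

Write $g=ux$ with $u\in U$ and $x\in D$. The elements $g$ and $x$ have the same eigenvalues on each factor. By complete reducibility of $D$-modules, $x-1$ is invertible on $\fv$. Hence $\fe(x)\supseteq\fr$, and $r\leq h_1$.
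\end{proof}

\begin{corollary}\label{poly}
Let $G$ be a poly-$\Z$ group satisfying $\E(n,h)$, and let $c_0=c_0(n,\eps)$. Then $h(\gamma_{c_0}(G))\leq\max\{2h-1,h^{1+\eps}\}$, and $h(\gamma_j(G))\leq\max\{2h-1,0\}$ for $j>m+qh$. If $G$ is orderable, these two bounds can be replaced by $h^{1+\eps}$ and $h$, respectively.
\end{corollary}

\begin{proof}
Proposition \ref{hull} and Lemma \ref{lie} give
$$h(\gamma_{c_0}(G))\leq r+(h-h_1)^{1+\eps},\qquad h(\gamma_j(G))\leq r.$$
The bounds for $\gamma_j(G)$ follow at once. If $r\leq h_1$, then $r+(h-h_1)^{1+\eps}\leq h^{1+\eps}$. This covers the orderable case and the case $h_1=0$. In the remaining case, note that the function $2t-1+(h-t)^{1+\eps}$ is convex on $[1,h]$. Its values at the ends are $1+(h-1)^{1+\eps}\leq h^{1+\eps}$ and $2h-1$.
\end{proof}

\section{The main theorem}

Increasing $m$ if necessary, we assume that $m\geq c_0(n,1)$. Then $h(\gamma_m(H))\leq h^2$ for every poly-$\Z$ group $H$ satisfying $\E(n,h)$. For a group $X$, let $X^*$ be the subgroup such that $X^*/X'$ is the torsion subgroup of $X/X'$.

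\begin{lemma}\label{local}
Let $G$ be a right-orderable group satisfying $\E(n,h)$. Then every finitely generated subgroup of $G$ is poly-$\Z$.
\end{lemma}

\begin{proof}
Each $E_n(x)$ is soluble, so it is locally indicable by Theorem \ref{law}. Being polycyclic, it is poly-$\Z$, and so its derived length is at most $h$. The condition that all $E_n(x)$ have derived length at most $h$ is a law. This law is nontrivial: in the free group on $x,y_1,y_2$ the elements $[y_1,{}_n\,x]$ and $[y_2,{}_n\,x]$ do not commute, so they generate a nonabelian free group. By Theorem \ref{law} again, $G$ is locally indicable.

Now assume that $G$ is finitely generated, and put $G_0=G$ and $G_{i+1}=G_i^*$. By \cite[Lemma 2.9]{Sh}, a finitely generated group in which all $E_n(x)$ are polycyclic has finitely generated derived subgroup. So each $G_i$ is finitely generated and each $G/G_i$ is poly-$\Z$. Therefore
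$$h(G/G_i)\leq h^2+h(G/\gamma_m(G))\quad\text{for all }i.$$
Local indicability gives $h(G/G_{i+1})>h(G/G_i)$ whenever $G_i\neq1$. Hence $G_i=1$ for some $i$.
\end{proof}

For groups that are not finitely generated a further argument is needed, because bounded Hirsch length does not imply finite generation. We use Malcev's theorem that a soluble group of automorphisms of a polycyclic group is polycyclic (see \cite[Chapter 2]{Se}).

\begin{lemma}\label{fg}
Let $G$ be a right-orderable group satisfying $\E(n,h)$. Then $\gamma_{2m}(G)$ is polycyclic.
\end{lemma}

\begin{proof}
Put $W=\gamma_m(G)$. By Lemma \ref{local}, $G$ is locally polycyclic, and the finitely generated subgroups of $W$ are poly-$\Z$ of Hirsch length at most $h^2$. Note also that $w-1\in\Delta^m$ for all $w\in W$.

\emph{Step 1. The group $G$ has a nilpotent normal subgroup $K$ with $G/K$ polycyclic.}

The series $W\geq W^*\geq W^{**}\geq\cdots$ reaches $1$ in at most $h^2$ steps, because the corresponding series of every finitely generated subgroup does. In particular $G$ is soluble. The factors are torsion-free abelian of finite rank. Refine the series to a finite series of normal subgroups of $G$ in which each factor $A$ is torsion-free and $A\otimes\Q$ is irreducible. Let $K$ be the intersection of the centralizers of these factors. As $K$ stabilizes the series and $\gamma_m(K)\leq W$, the group $K$ is nilpotent.

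Let $A$ be a factor on which $G$ acts nontrivially. The image of $\Q G$ in $\operatorname{End}(A\otimes\Q)$ is a simple algebra, and the image of $\Delta$ is a nonzero ideal of it. So some element of $\Delta^m$ acts as the identity. The group $A(g-1)^n$ is a section of $E_n(g)$, so Lemma \ref{module} applies and shows that $A$ is finitely generated. By Malcev's theorem $G/C_G(A)$ is polycyclic. Hence so is $G/K$.

\emph{Step 2. The normal closure in $G$ of each $w\in W$ is polycyclic.}

Let $K$ have class $e$, let $L$ be the Lie algebra of its rational completion, and let $M$ be the additive group generated by $\log K$. Fix $g\in G$. For $y\in K$, the Baker--Campbell--Hausdorff formula shows that $\log[y^t,{}_n\,g]$ is a polynomial in $t$ of degree at most $e$. The coefficient of $t$ is $(\log y)(g-1)^n$. By interpolation, this coefficient is a rational combination of the values at $t=0,\dots,e$, with coefficients independent of $y$. These values lie in the small set $\log(E_n(g)\cap K)$. So $M(g-1)^n$ is finitely generated. By Lemma \ref{module}, $M\rho$ is small for every $\rho\in\Delta^m$.

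Let $L_1$ be the span of $\log(K\cap W)$, a finite-dimensional ideal of $L$. For $u\in K\cap W$ the operator $\ad(\log u)$ is a polynomial in $u-1$ without constant term, so $[M,\log u]$ is small. Every element of $L_1$ is a rational multiple of some such $\log u$. Therefore
\begin{equation}\label{small}
[S,M]\text{ is a small subset of $L_1$ whenever $S$ is one.}
\end{equation}

Now take $w\in W$. The set $S=M(w-1)$ is small. It lies in $L_1$, because $[K,w]\leq K\cap W$. For $y\in K$ put $a=\log y$ and $v=a(w-1)\in S$. Then
$$\log[y,w]=\log\big(\exp(-a)\exp(a+v)\big).$$
The right side is a Lie polynomial in $a$ and $v$ that vanishes when $v=0$. So it is a fixed rational combination of brackets $[v,b_1,\dots,b_j]$ with $0\leq j<e$ and $b_i\in\{a,v\}\subseteq M$. By \eqref{small}, the set of all $\log[y,w]$ with $y\in K$ is small. Thus $[K,w]$ is finitely generated.

By Step 1 we can write $G=KH$ with $H$ finitely generated. All conjugates of $w$ lie in $\langle w,[K,w],H\rangle$. This group is finitely generated, hence polycyclic.

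\emph{Step 3. Conclusion.}

Choose a finite set $Y\subseteq W$ that generates $W$ modulo $K\cap W$ and is such that $\log(Y\cap K)$ spans $L_1$. By Step 2, its normal closure $W_0$ is polycyclic. An element centralizing $W_0$ acts trivially on $L_1$. So it centralizes $K\cap W$, and therefore $W$. By Malcev's theorem $G/C_G(W)$ is polycyclic. In particular $W/Z$ is polycyclic, where $Z=Z(W)$. Enlarging $Y$, we may assume that $W=ZW_0$.

Let the finite set $X$ generate $G$ modulo $C_G(W)$. As an $\langle X\rangle$-module, $[Z,{}_m\,G]$ is generated by the finitely many groups
$$Z(x_1-1)\cdots(x_m-1),\qquad x_1,\dots,x_m\in X.$$
Each of them is finitely generated by Lemma \ref{module}. So $[Z,{}_m\,G]$ lies in a finitely generated subgroup of $G$ and is polycyclic. Finally, $\gamma_{2m}(G)=[W,{}_m\,G]\leq W_0\,[Z,{}_m\,G]$.
\end{proof}

It remains to put the pieces together. Here is Theorem \ref{main} once more.
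\medskip

\noindent{\sc Theorem.} {\em For every $n\geq1$ and $\eps>0$ there is $c=c(n,\eps)$ such that, in any right-orderable group $G$ satisfying $\E(n,h)$, the subgroup $\gamma_c(G)$ is polycyclic of Hirsch length at most $\max\{2h-1,h^{1+\eps}\}$. If $G$ is orderable, then $\gamma_c(G)$ is nilpotent of Hirsch length at most $h^{1+\eps}$.}

\begin{proof}
Let $c=\max\{2m,c_0(n,\eps)\}$. By Lemma \ref{fg}, $\gamma_c(G)$ is polycyclic. Being finitely generated, it coincides with $\gamma_c(H)$ for some finitely generated subgroup $H$. By Lemma \ref{local}, $H$ is poly-$\Z$, and Corollary \ref{poly} gives the bounds. If $G$ is orderable, then $\gamma_c(H)\leq H'$ is nilpotent by Proposition \ref{hull}(4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
Let $d=2m+q$. For $h\geq1$ we have $dh\geq2m$ and $dh>m+qh$. Repeat the preceding proof with $dh$ in place of $c$, using the bounds for $\gamma_j$ in Corollary \ref{poly}.
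\end{proof}

\section{On the sharpness of the bounds}

1. Fix $c\geq2$ and let $G$ be the free nilpotent group of class $c$ and rank $k$. It is orderable. In its Lie algebra, the ideal generated by $\log x$ is spanned by the left-normed brackets of $\log x$ with fewer than $c$ generators. As $E_n(x)$ lies in the normal closure of $x$, the group satisfies $\E(n,h)$ with $h=ck^{c-1}$, for every $n$. By Witt's formula, $h(\gamma_c(G))$ is asymptotic to $k^c/c$ as $k\to\infty$. So $h(\gamma_c(G))/h$ is unbounded, and no choice of $c$ independent of $h$ yields a linear bound in Theorem \ref{main}.

\smallskip
2. Let $h\geq2$, $\theta=2^{1/h}$ and $A=\Z[\theta]\subseteq\R$. The number $\lambda=\theta-1$ is a positive unit of $A$, different from $1$. The group $G=A\rtimes\langle\lambda\rangle$ is orderable lexicographically. It satisfies $\E(n,h)$, since $G'\leq A\cong\Z^h$. For every $j\geq2$ the subgroup $\gamma_j(G)=(\lambda-1)^{j-1}A$ has Hirsch length $h$.

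\smallskip
3. Let $h=2^{s-1}$ and $n\geq2$. Let $A$ be free abelian, with a basis indexed by the $2h-1$ nontrivial homomorphisms $\chi\colon\Z^s\to\{\pm1\}$. Let $g\in\Z^s$ multiply the basis vector indexed by $\chi$ by $\chi(g)$. The group $G=A\rtimes\Z^s$ is poly-$\Z$, hence right-orderable. If $x\in Ag$, then $E_n(x)\leq A(g-1)$, which has rank at most $h$. So $G$ satisfies $\E(n,h)$. For every $j\geq2$ the subgroup $\gamma_j(G)=2^{j-1}A$ has Hirsch length $2h-1$.

\end{document}
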